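\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bydef}{\stackrel{\mathrm{def}}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dist}{\operatorname{dist}}

\title{Quasicrystalline ground states of the\\ two-scale Swift-Hohenberg energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pattern that is stable on a torus has been compared only with nearby functions of the same periods. To find the pattern that a variational model prefers, one has to minimize the energy per unit area over all configurations of the plane. We do this for the Swift-Hohenberg energy with two length scales introduced by Lifshitz and Petrich, close to onset and to the melting line. We prove that the uniform state freezes, in a first order transition, into an exactly quasiperiodic pattern with twelvefold symmetry. Neither symmetry nor periodicity is imposed on the competitors. The ground state is unique up to rotations, translations and two phason shifts, and no periodic pattern attains its energy. The proof combines a sharp inequality based on the root system $D_4$, a KAM construction, a local energy inequality, and a compactness argument that excludes defects.
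\end{abstract}

\section{Introduction}

Much of what is known about stable patterns in variational systems is proved within a class of functions chosen in advance. Van den Berg and Williams~\cite{BW} optimize patterns with a prescribed space group. Van den Berg and Blanco~\cite{BB} recently removed the symmetry assumption, and determined the stability of solutions of the Swift-Hohenberg equation on a given torus. The period remains prescribed, and the comparison is local. The underlying question is which pattern has the least energy when nothing is prescribed. In this paper we answer it for a standard model in which the answer cannot be found on any torus.

We keep the quadratic-cubic nonlinearity of~\cite{BB} and let the linear part select two wave numbers,
\begin{equation}\label{eq:LP}
 \partial_t u=-P^2u-\mu u+\gamma u^2-u^3,\qquad P\bydef(1+\Delta)(q^2+\Delta),\qquad q\bydef2\cos\tfrac{\pi}{12},
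\end{equation}
with $x\in\R^2$. Lifshitz and Petrich~\cite{LP} proposed~\eqref{eq:LP} to explain the twelvefold quasipatterns seen in Faraday experiments~\cite{EF}, and it is now a basic model for soft quasicrystals~\cite{SBL}. It is the gradient flow of the energy with density
\begin{equation}\label{eq:density}
 \tfrac12(Pu)^2+\tfrac\mu2u^2-\tfrac\gamma3u^3+\tfrac14u^4 .
\end{equation}
A \emph{state} is a translation invariant probability measure on $H^4_{\rm loc}(\R^2)$, and its energy is the expected integral of~\eqref{eq:density} over a unit square. Every periodic or quasiperiodic function defines a state, by a random shift. A \emph{ground state} is a state of least energy.

We identify $\R^2$ with $\mathbb C$ and set $\zeta\bydef e^{i\pi/6}$, so that $|1+\zeta|=q$. Let
\[
 \cM\bydef\mathbb Z[\zeta],\quad \cR\bydef\{\zeta^j,\ \zeta^j(1+\zeta):0\le j<12\},\quad m_*\bydef\frac{128}{1269},\quad a(m)\bydef\frac{4+\sqrt{16-141m}}{141}.
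\]
The group $\cM$ has rank four and is dense in the plane. Our result is the following.

\begin{theorem}\label{th:intro}
There are $m_0\in(0,m_*)$, $\gamma_0>0$ and a function $m_c(\gamma)>m_0$, with $m_c(\gamma)\to m_*$ as $\gamma\to0$, such that the following holds for all $0<\gamma\le\gamma_0$ and $\mu=m\gamma^2$.
\begin{enumerate}[(a)]
\item For $m>m_c$ the only ground state is $u=0$.
\item For $m_0\le m\le m_c$, equation~\eqref{eq:LP} has a stationary solution
\[
 \tilde u(x)=\sum_{k\in\cM}\tilde u_k e^{i\lambda k\cdot x}=\gamma\,a(m)\sum_{k\in\cR}e^{i\lambda k\cdot x}+O(\gamma^3),\qquad\lambda=1+O(\gamma^3),
\]
with twelvefold dihedral symmetry, whose coefficients decay exponentially on $\cM\cong\mathbb Z^4$.
\item For $m_0\le m<m_c$, a state is a ground state if and only if it is concentrated on the five-dimensional family obtained from $\tilde u$ by rotating it and by multiplying its coefficients by a character of $\cM$. For $m=m_c$ the same holds with $u=0$ added to the family.
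\end{enumerate}
\end{theorem}

The characters form a four-dimensional torus. Two of its directions are the translations, and the other two are called phasons.

\begin{corollary}\label{cor:intro}
Let $0<\gamma\le\gamma_0$ and $m_0\le m<m_c$.
\begin{enumerate}[(a)]
\item Every periodic function has strictly larger mean energy than $\tilde u$.
\item Let $u_n$ minimize the energy on the square torus of side $n$, and let $R,t>0$. The fraction of points $x$ such that $u_n$ is uniformly within $t$ of a member of the above family on $B_R(x)$ tends to $1$.
\item No compactly supported perturbation lowers the energy of $\tilde u$. In particular, $\tilde u$ is spectrally stable in $L^2(\R^2)$.
\end{enumerate}
\end{corollary}

The quasicrystalline phase of~\eqref{eq:LP} was predicted in~\cite{LP,SBL} by comparing a list of candidates in the limit $\gamma\to0$, and $m_*$ is the value given by this comparison. Numerical phase diagrams beyond this limit are in~\cite{JTZS}. We know of no earlier proof that the quasicrystal is optimal, even in the limit. For equations with one length scale, existence of quasipatterns, which is a small divisor problem, was proved in~\cite{BIS,IR}; these results do not concern minimality. Rigorous results on ground states of rotation invariant models, such as~\cite{Theil,MS,Reggiani}, establish periodic order; see~\cite{BL} for a review.

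The proof has four steps.
\begin{enumerate}
\item As $\gamma\to0$, the spectrum is confined to two circles, which are a union of rotated copies of $\cR$. The cubic term is additive over these copies, and the quartic term is superadditive for an arithmetic reason. This reduces the limit problem to an inequality in 24 variables (Section~\ref{sec:limit}).
\item We continue the minimizer to $\gamma>0$ by Newton's method. The small divisors are handled with the approximate null vectors given by the symmetries, an idea taken from Moser~\cite{Moser} and Salamon and Zehnder~\cite{SZ} (Section~\ref{sec:KAM}).
\item We add terms of mean zero to the energy density, so that the excess energy is nonnegative wherever a configuration is close to a quasicrystal (Section~\ref{sec:stability}).
\item We show that the remaining set, that of the defects, is empty. We divide the state by the probability of a defect and pass to the limit. This gives a possibly infinite invariant measure, which is incompatible with step~1 (Section~\ref{sec:results}).
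\end{enumerate}
Section~\ref{sec:setting} sets up the problem, Section~\ref{sec:conclusion} discusses limitations, and three lemmas are proved in the appendices. The only numerical input is a table of sixteen angles.

\section{Setting up the problem}\label{sec:setting}

\subsection{Variational structure}

We put $u=\gamma v$ and divide the energy by $\gamma^4$. The energy of a state $\PP$ becomes
\[
 \mathcal E(\PP)\bydef\E\Bigl[\frac1{2\gamma^2}(Pv)^2+W(v)\Bigr],\qquad W(v)\bydef\frac m2v^2-\frac13v^3+\frac14v^4 .
\]
Here and below, the expectation of a field includes the average over a unit square. We regard states as measures on $C(\R^2)$ with locally uniform convergence, and we write $\tau_xv\bydef v(x+\cdot)$. The symbol $p(k)\bydef(1-|k|^2)(q^2-|k|^2)$ of $P$ vanishes on $\Sigma\bydef\{|k|=1\}\cup\{|k|=q\}$.

Translations act unitarily on $L^2(\PP)$, so every square integrable field $x\mapsto f(\tau_xv)$ has a spectral measure. We call its support the spectrum of $f$. For two fields in $L^4$ with compact spectra, the spectrum of the product lies in the sum of the spectra. If $\PP$ is ergodic, an atom at $k$ corresponds to a component $a_ke^{ik\cdot x}$ with $|a_k|$ nonrandom.

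\subsection{Fourier setting and resonances}

Let $k\mapsto k^*$ be the ring automorphism of $\cM$ with $\zeta^*=\zeta^5$. For $\theta=(y,z)\in\R^2\times\R^2$ let $\langle k,\theta\rangle\bydef k\cdot y+k^*\cdot z$. The functions $e^{i\langle k,\theta\rangle}$, $k\in\cM$, are the Fourier modes of a four-dimensional torus $\T$. We write $\partial$ for the gradient in $\theta$ and $D$ for the gradient in $y$. A real function on $\T$ is \emph{symmetric} if its Fourier coefficients are invariant under the dihedral group generated by $k\mapsto\zeta k$ and $k\mapsto\bar k$. Symmetric functions are even.

A \emph{star} is a rotated copy of $\cR$. The stars partition $\Sigma$. We set
\[
 \cS\bydef(\cR+\cR)\setminus\{0\},\qquad N(k)\bydef\frac{|k|^2+q^2|k^*|^2}{1+q^2}.
\]

\begin{lemma}\label{lem:res}
\begin{enumerate}[(a)]
\item $\cM\cap\Sigma=\cR$, and $|k||k^*|\ge1$ for $k\in\cM\setminus\{0\}$.
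\item With the quadratic form $N$, the set $\cR$ is the root system $D_4$, scaled to length one.
\item Three vectors of $\Sigma$ with sum zero lie in the same star.
\item For every $k\in\Sigma\setminus\cR$ there is at most one $Q\in\cS$ with $k-Q\in\Sigma$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:res}. The link between $D_4$ and twelvefold symmetry is classical~\cite{BJS}. We use the following standard properties of $D_4$. A vector $Q\in\cS$ with $N(Q)=1,2,3,4$ has $8,6,2,1$ ordered representations as a sum of two roots, respectively. The twelve pairs $\pm k$ split into three \emph{frames} of four mutually orthogonal pairs. Any two pairs from different frames lie in exactly one subsystem $A_2$, whose third pair is in the third frame.

\subsection{The Hessian}

From now on $m$ lies in a small neighbourhood of $m_*$. With $a=a(m)$ let
\[
 U_m(\theta)\bydef a\sum_{k\in\cR}e^{i\langle k,\theta\rangle},\qquad U_*\bydef U_{m_*}.
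\]
The means of $U_m^2,U_m^3,U_m^4$ are $24a^2,192a^3,3384a^4$. Since $m-8a+141a^2=0$, the function $W'(U_m)$ has no Fourier modes in $\cR$. The mean of $W(U_m)$ vanishes at $m_*$, where $a=16/423$, and its derivative in $m$ is $12a^2>0$. We denote by $\cQ_*$ the set of functions $x\mapsto U_*(\theta+(Rx,0))$ with $\theta\in\T$ and $R\in SO(2)$, and we put $\cC_*\bydef\cQ_*\cup\{0\}$.

The Fourier coefficients of $V\bydef W''(U_m)$ are $V_0=m+72a^2$ and, for $Q\in\cS$,
\[
 V_Q=24a^2-2a,\quad18a^2,\quad6a^2,\quad3a^2\qquad\text{if }N(Q)=1,2,3,4 .
\]
All others vanish. We define the matrices
\[
 H\bydef(V_{k-k'})_{k,k'\in\cR},\qquad G(\xi)\bydef\operatorname{diag}\bigl((\nabla p(k)\cdot\xi)^2\bigr)_{k\in\cR},\qquad(Z_0\psi)_k\bydef ia\langle k,\psi\rangle\quad(\psi\in\mathbb C^4).
\]
The graph $N(k-k')=1$ on $\cR$ is that of the 24-cell. Its eigenvalues are $8,0,-4$ on even functions and $4,-2$ on odd functions, and the eigenspace for $4$ is the range of $Z_0$. On these five eigenspaces the graph $N(k-k')=2$ has the eigenvalues $6,-2,6,0,0$. At $m_*$ we have $V_0=142.5a^2$, and $V_Q=-28.875a^2$ for $N(Q)=1$. So the corresponding eigenvalues of $H/a^2$ are $70.5$, $109.5$, $345$, $0$, $209.25$. For every $m$ the fourth eigenvalue of $H$ equals $m-8a+141a^2=0$. Hence, near $m_*$,
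\begin{equation}\label{eq:hess}
 H\ge0,\qquad\ker H=\operatorname{ran}Z_0,\qquad V_0>\max_{\cS}|V_Q|,\qquad Z_0^*G(\xi)Z_0\ge c|\xi|^2 .
\end{equation}
The last bound holds because at most one pair $\pm k$ is perpendicular to $\xi\ne0$ in the plane, and the other roots span $\R^4$.

\begin{lemma}\label{lem:blocks}
There are $c,r_0>0$ such that the following holds for small $\varepsilon>0$ and $|\lambda-1|\le\varepsilon^2$. Call $k\in\R^2$ \emph{near} if $\dist(k,\cR)\le r_0$ or $\dist(k,\Sigma)\le\sqrt\varepsilon$, and \emph{far} otherwise. Then $\varepsilon^{-2}p(\lambda k)^2\ge c/\varepsilon$ for far $k$. On the near vectors the matrix $\varepsilon^{-2}p(\lambda k)^2\delta_{kk'}+V_{k-k'}$ is block diagonal. The blocks $\cR+\xi$ with $|\xi|\le\varepsilon$ equal $H+G(\xi/\varepsilon)+O(\varepsilon)$ and are at least $H$. All other blocks have size at most $24$ and are at least $c$.
\end{lemma}
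\begin{proof}
The bound for far $k$ holds since the zeros of $p$ are simple. By Lemma~\ref{lem:res}(a) we may take $3r_0$ smaller than the distance from $(\cR+\cS)\setminus\cR$ to $\Sigma$. Then, for small $r_0$, each set $\cR+\xi$ with $|\xi|\le r_0$ is a block, and for $|\xi|\le\varepsilon$ the claim is Taylor's formula. For $|\xi|>\varepsilon$, replacing $\varepsilon^{-2}$ by $|\xi|^{-2}$ bounds the block from below by $H+G(\xi/|\xi|)+O(r_0)$. This is positive definite by~\eqref{eq:hess} if $r_0$ is small. By Lemma~\ref{lem:res}(d) and compactness, for small $\varepsilon$ every other near vector is coupled to at most one near vector. These blocks are at least $V_0-\max|V_Q|$.
\end{proof}

\section{The limit problem}\label{sec:limit}

In this section $m=m_*$.

\begin{theorem}\label{th:limit}
Let $\PP$ be a state with $Pv=0$ and $\E v^4<\infty$. Then $\E W(v)\ge0$, with equality only if $\PP$ is concentrated on $\cC_*$.
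\end{theorem}

We begin with a single star.

\begin{lemma}\label{lem:star}
Let $v=\sum_{k\in\cR}a_ke^{ik\cdot x}$ be real. The mean of $W(v)$ is nonnegative, and it vanishes only if $v\in\cC_*$.
\end{lemma}
\begin{proof}
Let $M_j$ be the mean of $v^j$. Let $b,b',b''\in\R^4$ list the moduli $|a_k|$ in the three frames. Each of the 16 subsystems $A_2$ contributes twelve terms to $M_3$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:cubic}
 |M_3|\le12\sum_{A_2}b_ib'_jb''_l\le24|b||b'||b''|\le24(M_2/6)^{3/2},\qquad\text{so}\quad3M_3^2\le8M_2^3 .
\end{equation}
Let $c_Q$ be the Fourier coefficients of $v^2$ and $X_j\bydef\sum_{N(Q)=j}|c_Q|^2$. Then $M_4=\sum_{j=0}^4X_j$, $X_0=M_2^2$ and $M_3^2\le M_2X_1$. If four roots have sum zero, then $N(k_1+k_2)+N(k_1+k_3)+N(k_1+k_4)=4$. Symmetrizing, as in~\cite{Foschi}, we get $\sum jX_j=\frac43M_4$, that is,
\[
 X_1=2X_2+5X_3+8X_4-4X_0 .
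\]
The sum of $|a_k|^2|a_{k'}|^2$ over ordered pairs equals $2X_4$ for $k'=\pm k$, and $X_3$ for $k,k'$ in different frames. Hence $X_3\le\frac23X_0$, and the sum over orthogonal pairs is $X_0-X_3-2X_4$. The latter is at least $X_2/6$ by the Cauchy-Schwarz inequality. Eliminating $X_1$ gives
\[
 16M_4-22X_0-27X_1=6\bigl(6X_0-6X_3-12X_4-X_2\bigr)+(2X_0-3X_3)\ge0 .
\]
With~\eqref{eq:cubic} we obtain $16M_2M_4\ge22M_2^3+27M_3^2\ge\frac{141}4M_3^2$. Therefore
\[
 \tfrac{m_*}2M_2+\tfrac14M_4\ge\bigl(\tfrac{m_*}2M_2M_4\bigr)^{1/2}\ge\tfrac13|M_3| .
\]
Suppose that $v\ne0$ and that the mean of $W(v)$ is zero. Then $M_3>0$ and~\eqref{eq:cubic} is a chain of equalities. So $b_ib'_j$ is proportional to $b''_l$ and $|b|=|b'|=|b''|$, which forces all $|a_k|$ to have the same value $t$. Moreover $a_ka_{k'}\bar a_{k+k'}>0$ whenever $k,k',k+k'\in\cR$. By induction on the height of a root, $a_k=te^{i\langle k,\theta\rangle}$ for some $\theta$. The mean of $W(v)$ is then $846t^2(t-16/423)^2$, so $v\in\cQ_*$.
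\end{proof}

Now let $\PP$ be as in Theorem~\ref{th:limit} and ergodic. The spectrum of $v$ lies in $\Sigma$. Let $\cR_\alpha$ be the countably many stars that carry atoms, and let $v_\alpha=\sum_{k\in\cR_\alpha}a_ke^{ik\cdot x}$ be the corresponding components of $v$. We write $S\bydef\E v^2$ and $S_\alpha\bydef\E v_\alpha^2$.

\begin{lemma}\label{lem:cubic}
$\E v^3=\sum_\alpha\E v_\alpha^3$.
\end{lemma}
\begin{proof}
Let $f,g,h\in L^4$ have spectrum in $\Sigma$. Split them, by a smooth partition of unity, into pieces $f_A,g_B,h_C$ with spectra in arcs of length $t$ that have bounded overlap. Then $\E f_Ag_Bh_C=0$ unless $0\in A+B+C$. By Lemma~\ref{lem:res}(c), each arc occurs in a bounded number of such triples, and for small $t$ the arcs $A$ and $B$ are transversal. So the spectra of $|f_A|^2$ and $|g_B|^2$, which lie in $A-A$ and $B-B$, meet only at $0$; this is the orthogonality used by Fefferman~\cite{Fefferman}. By ergodicity $\|f_Ag_B\|_2=\|f_A\|_2\|g_B\|_2$. Hence $|\E fgh|\le C\max_A\|f_A\|_2\|g\|_2\|h\|_2$. Letting $t\to0$, we may replace the maximum by the square root of the largest atom of $f$.

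Now let $v_I$ be the sum of the $v_\alpha$ over a finite set $I$, and take $f=v-v_I$. We find that $\E v^3-\E v_I^3=\E f(v^2+vv_I+v_I^2)\to0$ as $I$ increases. Finally, $\E v_I^3=\sum_I\E v_\alpha^3$ by Lemma~\ref{lem:res}(c).
\end{proof}

\begin{lemma}\label{lem:quartic}
Let $\Gamma_\alpha$ be the largest modulus of a Fourier coefficient of $Y_\alpha\bydef v_\alpha^2-S_\alpha$. Then $2\Gamma_\alpha\le S_\alpha$ and
\[
 \E v^4\ge\sum_\alpha\E v_\alpha^4+\sum_\alpha(S_\alpha-2\Gamma_\alpha)(S-S_\alpha).
\]
\end{lemma}
\begin{proof}
For $Q\in\cS$, the roots $k$ with $Q-k\in\cR$ lie in an affine hyperplane of $\R^4$ that misses the origin. They contain no opposite pair, so $|\sum a_ka_{Q-k}|$ is at most half of $\sum_\cR|a_k|^2$. This gives $2\Gamma_\alpha\le S_\alpha$.

Let $w_\alpha\bydef v-v_\alpha$. By Lemma~\ref{lem:res}(a), the finite spectrum of $v_\alpha Y_\alpha$ meets $\Sigma$ only in $\cR_\alpha$, so $\E v_\alpha w_\alpha Y_\alpha=0$. For a finite set $I$, expanding $\E(v^2-S-\sum_IY_\alpha)^2\ge0$ therefore gives
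\[
 \E v^4\ge S^2+\sum_{\alpha\in I}(\E v_\alpha^4-S_\alpha^2)+\sum_{\alpha\in I}\E\Bigl[Y_\alpha\Bigl(2w_\alpha^2-\sum_{\beta\in I\setminus\{\alpha\}}v_\beta^2\Bigr)\Bigr].
\]
Fix $\alpha$, rotate so that $\cR_\alpha=\cR$, and let $c_Q$ be the coefficients of $Y_\alpha$. Since $\Sigma\cap(\Sigma+Q)$ is finite, only atoms contribute to the last expectation. It is a sum of terms $\E\,\bar c_Qa_k\bar a_{k-Q}$, with weights $1$ or $2$, over $Q\in\cS$ and $k,k-Q\in\Sigma\setminus\cR$. By Lemma~\ref{lem:res}(d), each vector occurs at most once as $k$ and at most once as $k-Q$. So the modulus of the sum is at most $2\Gamma_\alpha(S-S_\alpha)$. We conclude with $S^2\ge S\sum_IS_\alpha$, letting $I$ increase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:limit}]
By ergodic decomposition we may assume that $\PP$ is ergodic. Then
\[
 \E W(v)\ge\sum_\alpha\E W(v_\alpha)+\frac{m_*}2\Bigl(S-\sum_\alpha S_\alpha\Bigr)+\frac14\sum_\alpha(S_\alpha-2\Gamma_\alpha)(S-S_\alpha),
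\]
and all terms are nonnegative. If they vanish, then $v=\sum v_\alpha$ and each $v_\alpha$ lies in $\cQ_*$. In that case $\Gamma_\alpha=S_\alpha/3$, so at most one star is present.
\end{proof}

\section{Existence of the quasipattern}\label{sec:KAM}

Let $P_\lambda$ be the multiplier $p(\lambda k)$ on $\T$. The function $U(\theta+(\lambda x,0))$ is a stationary solution if
\[
 F(U)\bydef P_\lambda\Lambda+W'(U)=0,\qquad\text{where }\Lambda\bydef\gamma^{-2}P_\lambda U .
\]
For $1\le r\le2$ we use the norms $\|U\|_{r,j}\bydef\sum_k|\hat U_k|(1+|k|+|k^*|)^je^{r(|k|+|k^*|)}$ and the algebra norm $\|U\|_r\bydef\|U\|_{r,0}$. By Lemma~\ref{lem:res}(a), $P_1$ is invertible on trigonometric polynomials without modes in $\cR$. We put $\Lambda_m\bydef-P_1^{-1}W'(U_m)$.

\begin{prop}\label{prop:KAM}
For small $\gamma>0$ and $m$ near $m_*$ there are $\lambda=1+O(\gamma^3)$ and a symmetric $U$ such that $F(U)=0$, $\|U-U_m\|_{1,10}\le C\gamma^2$, $\|\Lambda-\Lambda_m\|_{1,10}\le C\gamma$ and
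\begin{equation}\label{eq:stress}
 \sum_{k\in\cM}k\cdot\nabla p(\lambda k)\,\hat U_k\hat\Lambda_k=0 .
\end{equation}
\end{prop}

Condition~\eqref{eq:stress} says that the mean stress vanishes. The main ingredient is an approximate inverse of $\mathcal L\bydef\gamma^{-2}P_\lambda^2+W''(U)$.

\begin{lemma}\label{lem:inverse}
Fix $C_0$, and let $\gamma$ be small and $|\lambda-1|\le\gamma^2$. Let $U$ be symmetric, with $\|U-U_m\|_{r,10}\le\gamma$ and $\|\Lambda\|_{r,10}\le C_0$. For every symmetric $g$ there is a symmetric $\phi$ such that, for $0<\sigma\le r-1$,
\[
 \|\phi\|_{r-\sigma,10}+\gamma^{-1}\|P_\lambda\phi\|_{r-\sigma,10}\le C\sigma^{-12}\|g\|_r,\qquad
 \|\mathcal L\phi-g\|_{r-\sigma}\le C\sigma^{-12}\|F(U)\|_r\|g\|_r .
\]
\end{lemma}
\begin{proof}
Adjoints refer to $L^2(\T)$, and operator norms to $\|\cdot\|_{r'}$ with any $1\le r'\le r$. For $\psi:\T\to\R^4$ let $Z\psi\bydef\psi\cdot\partial U$. Let $\Pi$ project onto the modes $\xi\in\cM$ with $|\xi|\le\gamma$. On the nonzero ones let $\omega$ be the multiplier $|\xi|/\gamma$. By Lemma~\ref{lem:res}(a), $\omega^{-1}\le|\xi^*|$, so $\omega^{-1}$ loses one derivative.

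\emph{The operator with a gap.} Let $K\bydef\mathcal L+Z\Pi Z^*$. We use Lemma~\ref{lem:blocks} with $\varepsilon=\gamma$. Let $K_0$ arise from $K$ by replacing $U$ by $U_m$ and deleting the off-diagonal entries that involve a far vector. Then $K_0^{-1}$ is bounded, and it is $O(\gamma)$ on the far modes. The difference $K-K_0$ is bounded, and it is $O(\gamma)$ between near modes. Hence $(K_0^{-1}(K-K_0))^2=O(\gamma)$ and $K^{-1}=K_0^{-1}+O(\gamma)$. Since $\gamma^{-1}|p|\le1+\gamma^{-2}p^2$, the operator $\gamma^{-1}P_\lambda K^{-1}$ is bounded as well.

\emph{The action on phases.} Put $A\psi\bydef\sum_\beta[P_\lambda,\psi_\beta]\partial_\beta U$ and $A'\psi\bydef\sum_\beta[P_\lambda,\psi_\beta]\partial_\beta\Lambda$. Then $P_\lambda Z\psi=A\psi+\gamma^2\psi\cdot\partial\Lambda$. Writing $F=F(U)$, we get
\[
 \mathcal LZ\psi=B\psi+\psi\cdot\partial F,\qquad B\bydef\gamma^{-2}P_\lambda A+A',\qquad Z^*B=\gamma^{-2}A^*A+\mathcal N,
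\]
where $\mathcal N\psi\bydef(A\psi)\partial\Lambda+(A'\psi)\partial U$. This is a differential operator in $D$ without a term of order zero. So $\mathcal N\psi=D\cdot\mathcal N_1D\psi+J\cdot D\psi$, with a differential operator $\mathcal N_1$ and a matrix of vector fields $J^{\alpha\beta}$. Integrating $\mathcal N\psi$ over $\T$ and using $P_\lambda\partial\Lambda=\partial F-W''(U)\partial U$ gives
\[
 D\cdot J^{\alpha\beta}=\partial_\alpha U\,\partial_\beta F-\partial_\beta U\,\partial_\alpha F .
\]
Since $U$ is even, $J$ is odd and has mean zero. Hence $J=D^\perp Y+J_1$ with $J_1\bydef D\Delta_y^{-1}(D\cdot J)$, where $Y$ has one derivative less than $J$. As $D^\perp Y\cdot D\psi=-D\cdot(YD^\perp\psi)$, we arrive at
\[
 \mathcal N\psi=D\cdot\mathcal N_2D\psi+J_1\cdot D\psi,\qquad\|J_1\|_{r-\sigma}\le C\sigma^{-2}\|F\|_r,
\]
where the coefficients of $\mathcal N_2$ are bounded in $\|\cdot\|_r$.

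\emph{The reduced operator.} Let $T\bydef\Pi(\gamma^{-2}A^*A+D\cdot\mathcal N_2D-B^*K^{-1}B)\Pi$. With $p_{k\xi}\bydef p(\lambda(k+\xi))-p(\lambda k)$, the entries of $A$ and $B$ from mode $\xi$ to mode $k+\xi$ are
\[
 p_{k\xi}\hat U_k\,i\langle k,\cdot\rangle\qquad\text{and}\qquad\bigl(\gamma^{-2}p_{k\xi}^2\hat U_k+2p_{k\xi}\hat\Lambda_k\bigr)\,i\langle k,\cdot\rangle .
\]
Here $|p_{k\xi}|\le C|\xi|(1+|k|)^3$. Thus $\gamma^{-1}A\omega^{-1}$, $B\omega^{-1}$ and their adjoints are bounded, and up to $O(\gamma)$ only the modes of $U_m$ contribute to them. Also $D\omega^{-1}=O(\gamma)$. Hence $\omega^{-1}T\omega^{-1}$ differs by $O(\gamma)$ from the multiplier
\[
 |\xi/\gamma|^{-2}Z_0^*\bigl(G-G(H+Z_0Z_0^*+G)^{-1}G\bigr)Z_0,\qquad G=G(\xi/\gamma).
\]
By~\eqref{eq:hess} we have $H+Z_0Z_0^*+G\ge(1+c)G$, and this multiplier is uniformly positive definite. So $\omega^{-1}T\omega^{-1}$ has a bounded inverse.

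\emph{The solution.} Since $Z^*g$ is odd and $B$ annihilates constants, we can define
\[
 \psi\bydef T^{-1}\Pi(Z^*-B^*K^{-1})g,\qquad w\bydef K^{-1}(g-B\psi),\qquad\phi\bydef Z\psi+w .
\]
This loses two derivatives, which gives the first estimate. All operators respect the symmetry. Moreover $\mathcal L\phi-g=\psi\cdot\partial F-Z\Pi Z^*w$. Applying $\Pi Z^*$ to $Kw+B\psi=g$ and using $Z^*\mathcal Lw=B^*w+w\,\partial F$, we find
\[
 (\Pi Z^*Z\Pi)\,\Pi Z^*w=-\Pi(w\,\partial F+J_1\cdot D\psi).
\]
Since $\Pi Z^*Z\Pi=Z_0^*Z_0+O(\gamma)$ is invertible on the range of $\Pi$, the second estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:KAM}]
Let $\lambda=1+t\gamma^2$ with $|t|\le1$, and $U^{(0)}\bydef U_m+\gamma^2P_1^{-1}\Lambda_m$. Let $U^{(n+1)}\bydef U^{(n)}+\phi$, with $\phi$ from Lemma~\ref{lem:inverse} for $g=-F(U^{(n)})$, $r=1+2^{-n}$ and $\sigma=2^{-n-1}$. The norms $f_n\bydef\|F(U^{(n)})\|_{1+2^{-n}}$ satisfy $f_0\le C\gamma^2$ and $f_{n+1}\le C2^{24n}f_n^2$. For small $\gamma$ this gives $\sum2^{12n}f_n\le C\gamma^2$. So the corrections to $U$ and $\Lambda$ add up to $O(\gamma^2)$ and $O(\gamma)$, and the hypotheses of the lemma persist by induction. The limit solves $F(U)=0$, and
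\[
 \Lambda=\Lambda_m+t\,a\sum_{k\in\cR}k\cdot\nabla p(k)\,e^{i\langle k,\theta\rangle}+O(\gamma).
\]
The iterates are continuous in $t$ and converge uniformly. So the left side of~\eqref{eq:stress} is continuous in $t$. It equals $t\,a^2\sum_\cR(k\cdot\nabla p(k))^2+O(\gamma)$, and hence vanishes for some $t=O(\gamma)$.
\end{proof}

\section{Stability}\label{sec:stability}

Let $U,\Lambda,\lambda$ be as in Proposition~\ref{prop:KAM}. Let $R_\varphi$ be the rotation by $\varphi$. For $g=(\theta,\varphi)\in\T\times S^1$ we put
\[
 K_\varphi x\bydef(\lambda R_\varphi x,0),\qquad U_g(x)\bydef U(\theta+K_\varphi x),\qquad\cQ\bydef\{U_g\},\qquad\cC\bydef\cQ\cup\{0\}.
\]
All $U_g$ have the same mean energy $e$, and we set $\bar e\bydef\min(e,0)$. The twelvefold symmetry gives a free action of $\mathbb Z_{12}$ on $\T\times S^1$ that does not change $U_g$. On the quotient, $g\mapsto U_g$ is an embedding into $L^2$ of any disc. This is clear for $U_*$, and it persists, with uniform constants, for $(\gamma,m)$ near $(0,m_*)$. Given a length $L$, we write
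\[
 |f|_R\bydef L^{-1}\|f\|_{L^2(B_R)},\qquad\delta(v)\bydef\min_{f\in\cC}|v-f|_L,\qquad d(v)\bydef\min_{f\in\cC_*}\|v-f\|_{L^\infty(B_{7L})}.
\]
The result of this section is the following local form of the energy.

\begin{prop}\label{prop:local}
There are $L,\eta,c,C>0$ such that the following holds for $(\gamma,m)$ near $(0,m_*)$. There are a continuous function $\rho$ on $C(\R^2)$ and a map $v\mapsto\ell\in C^\infty(\R^2)$ that commutes with translations, with $|\ell|\le C$, such that, with $h\bydef Pv-\gamma^2\ell$:
\begin{enumerate}[(a)]
\item $\mathcal E(\PP)-\bar e=\frac1{2\gamma^2}\E h^2+\E\rho$ for every state of finite energy;
\item $\rho\ge c\delta^4-C$ for all $v$;
\item $\rho\ge c\delta^2-C|h|_{3L}^2$ for all $v\in H^4_{\rm loc}$ with $d(v)\le\eta$;
\item as $(\gamma,m)\to(0,m_*)$, $\rho$ converges uniformly on compact sets to a function $\rho_*$, and $\E\rho_*=\E W(v)$ in the setting of Theorem~\ref{th:limit}.
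\end{enumerate}
\end{prop}

\subsection{Terms of first and second order}

The first lemma says that deforming the quasipattern changes the energy density, to first order, by a divergence. It is proved in Appendix~\ref{app:null}.

\begin{lemma}\label{lem:null}
For a smooth map $x\mapsto(\theta,\varphi)$ let $s\bydef\nabla\theta-K_\varphi$. Let $\varsigma$ be the sum of the moduli of $s$, $\nabla\varphi$ and their derivatives up to order three. Where $\varsigma\le1$,
\[
 U(\theta)P[\Lambda(\theta)]-\tfrac{\gamma^2}2\Lambda(\theta)^2+W(U(\theta))=e+\operatorname{div}X+O(\varsigma^2).
\]
Here $X$ is a $\mathbb Z_{12}$-invariant polynomial in $s$, $\nabla\varphi$ and their derivatives. Its coefficients are smooth functions of $(\theta,\varphi)$ that converge in $C^\infty$ as $(\gamma,m)\to(0,m_*)$. The error bound is uniform in $(\gamma,m)$.
\end{lemma}

For the second lemma, fix a radial $\chi\in C_c^\infty(B_2)$ with $\chi>0$ on $\bar B_1$ and $\int\chi^2=1$, and let $\chi_L\bydef L^{-1}\chi(\cdot/L)$. We take $m=m_*$ and evaluate $V$ and $\partial U_*$ at $\theta_0+(x,0)$, for an arbitrary $\theta_0$. The tangent space $\mathcal T$ to $\cQ_*$ consists of the functions $(b+b'(x^\perp,0))\cdot\partial U_*$ with $b\in\R^4$ and $b'\in\R$.

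\begin{lemma}\label{lem:coercive}
Fix $C_0,\kappa>0$. For every sufficiently small $c>0$, the following holds for all $L$ that are large in terms of $c$. If $|\phi|_{3L}\le1$, $|P\phi|_{3L}\le L^{-2}$ and $|\psi|+L\sum_{j=1}^4|\nabla^j\psi|\le C_0$ on $B_{2L}$, then
\[
 I\bydef\int\chi_L^2V(\phi-\psi\cdot\partial U_*)^2\ge c\Bigl(\min_{f\in\mathcal T}|\phi-f|_L^2-\kappa\Bigr).
\]
\end{lemma}
\begin{proof}
It suffices to show, for every sequence with $L\to\infty$, that $\liminf I\ge0$, and that $I\to0$ implies $\min_{\mathcal T}|\phi-f|_L\to0$. Let $w\bydef\chi_L(\phi-\psi\cdot\partial U_*)$. By interior elliptic estimates, $\|w\|_2\le C$ and $\|Pw\|_2\le C/L$. Lemma~\ref{lem:blocks} with $\lambda=1$ and Plancherel's theorem give
\[
 \int Vw^2+\varepsilon^{-2}\|Pw\|_2^2\ge c'\|w-\psi'\cdot\partial U_*\|_2^2-C\varepsilon\|w\|_2^2 ,
\]
where $\psi'$ has Fourier transform supported in $\bar B_\varepsilon$ and $\|\psi'\|_2\le C\|w\|_2$. Here $\psi'\cdot\partial U_*$ is the projection onto $\ker H$ in the blocks with $|\xi|\le\varepsilon$, and the last term pays for the coupling between near and far modes. Take $\varepsilon=1/(tL)$ with $t>0$ fixed. Then $\varepsilon^{-2}\|Pw\|_2^2\le Ct^2$. Since $t$ is arbitrary, $\liminf I\ge0$.

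Suppose that $I\to0$. For fixed $t$, the functions $L\psi'(L\,\cdot)$ and $\psi(L\,\cdot)$ are bounded and equicontinuous on $B_1$. So, along a subsequence, there is a continuous $\Psi_t$ with $\limsup|\phi-\Psi_t(\cdot/L)\cdot\partial U_*|_L\le Ct$. Take a diagonal subsequence for $t=1/j$. Since the mean of $\partial U_*\otimes\partial U_*$ is positive definite, the $\Psi_t$ converge in $L^2(B_1)$ to some $\Psi=(\Psi^y,\Psi^z)$, and $|\phi-\Psi(\cdot/L)\cdot\partial U_*|_L\to0$.

Now test $P\phi$ against $L^{-1}b(x/L)e^{-ik\cdot x}$, with $k\in\cR$ and $b\in C_c^\infty(B_1)$. In the limit we obtain $k\cdot\nabla\langle k,\Psi\rangle=0$ in $B_1$. In complex notation this reads
\[
 \alpha_0|k|^2+\operatorname{Re}\bigl(\alpha_1k^2+\alpha_2k^*\bar k+\alpha_3k^*k\bigr)=0,
\]
where the distributions $\alpha_0,\alpha_1$ are the components of the symmetric part of $\nabla\Psi^y$, and $\alpha_2,\alpha_3$ those of $\nabla\Psi^z$. For $k=\zeta^j$ the four monomials are $1,\zeta^{2j},\zeta^{4j},(-1)^j$, so $\alpha_0=\alpha_1=\alpha_2=\operatorname{Re}\alpha_3=0$. For $k=1+\zeta$ we have $k^*k=i$, so $\alpha_3=0$. Hence $\Psi^z$ is constant and $\Psi^y$ is an infinitesimal rigid motion. This means that $\Psi(\cdot/L)\cdot\partial U_*\in\mathcal T$.
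\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}

We choose first $c_1$, then $L$, then $\eta_1$, then $\eta$, and finally the neighbourhood of $(0,m_*)$.

\emph{Construction.} Suppose that $\tau_xv$ is uniformly within $\eta_1$ of an element of $\cQ_*$ on $B_{2L+1}$. For small $\eta_1$, the function
\[
 g\mapsto\int\chi_L(x'-x)^2\bigl(v(x')-U_g(x'-x)\bigr)^2dx'
\]
has a nondegenerate minimizer $(\theta(x),\varphi(x))$, unique modulo $\mathbb Z_{12}$. It is smooth in $x$, and its derivatives are bounded and depend continuously on $v$, $U$ and $\lambda$. Let $d'$ be the distance to $\cQ_*$ in $L^\infty(B_{3L})$. Let $\beta$ be the mollification, at radius one, of $x\mapsto b(d'(\tau_xv))$, where $b$ is continuous, equals $1$ on $[0,\eta_1/2]$ and vanishes on $[\eta_1,\infty)$. Let $x_1,\dots,x_n$ be the points of $\frac L2\mathbb Z^2\cap B_{6L}$, and $\tilde\delta\bydef\min(\delta,1)$. We define $\ell\bydef\beta\Lambda(\theta)$ and
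\begin{align*}
 \rho_1&\bydef\int\chi_L^2\Bigl(vP\ell-\frac{\gamma^2}2\ell^2+W(v)-\operatorname{div}(\beta X)\Bigr)-\bar e,\\
 \rho&\bydef\rho_1+\frac{c_1}n\sum_{i=1}^n\bigl(\tilde\delta(\tau_{x_i}v)^2-\tilde\delta(v)^2\bigr).
\end{align*}
The fields $\ell$ and $\beta X$ are bounded, together with their derivatives. This gives (b). By translation invariance, $\E\,vP\ell=\E\,\ell Pv$, and the divergence and the last sum have expectation zero. This gives (a), after completing the square, and also (d).

For (c) it suffices to prove that $d(v)\le\eta$ implies
\begin{equation}\label{eq:goal}
 \rho_1\ge c_1\Bigl(\delta(v)^2-\frac1{2n}\sum_i\delta(\tau_{x_i}v)^2\Bigr)-C|h|_{3L}^2 .
\end{equation}
If $v$ is close to $0$, then $\beta=0$ and $W(v)\ge\frac m4v^2$ on $B_{2L}$. So~\eqref{eq:goal} holds for $c_1$ small, independently of $L$.

\emph{Near a quasicrystal.} Otherwise $\beta=1$ on $B_{3L}$. Let $g_0=(\theta_0,\varphi_0)$ minimize $t\bydef|v-U_{g_0}|_{5L}$, and put $\phi\bydef v-U_{g_0}$. We write $o(1)$ for quantities that, for fixed $L$, tend to zero with $\eta$, $\gamma$ and $m-m_*$. Define $\psi$ and $\vartheta$ by
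\[
 \theta(x)=\theta_0+K_{\varphi_0}x+\psi(x),\qquad\varphi(x)=\varphi_0+\vartheta(x)/L .
\]
Up to errors $o(1)t$, in any fixed number of derivatives, $(\psi(x),\vartheta(x))$ are the coefficients of the orthogonal projection of $\phi$, with weight $\chi_L(\cdot-x)^2$, onto the five functions $\partial_\alpha U$ and $L^{-1}(\cdot-x)^\perp\cdot\nabla U_{g_0}$. For large $L$ their Gram matrix is uniformly positive definite. The point $x$ enters only through smooth functions of $(x'-x)/L$. Hence, with constants independent of $L$,
\[
 |\nabla^j\psi|+|\nabla^j\vartheta|\le CL^{-j}t\quad(0\le j\le4),\qquad\varsigma\le Ct/L\qquad\text{on }B_{3L}.
\]
In the same way, on the tangent space at $U_{g_0}$ the $L^2$ norms over all discs of radius $L/2$ in $B_{7L}$ are uniformly equivalent. Comparing the best approximations of $v$ on neighbouring discs $B_L(x_i)$ therefore gives
\begin{equation}\label{eq:chain}
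 t^2\le C_1\sum_i\delta(\tau_{x_i}v)^2 ,
\end{equation}
where $C_1$, like $n$, does not depend on $L$.

Let $w\bydef v-U(\theta)$. We have $\|w\|_{L^\infty(B_{2L})}=o(1)$ and $P[\Lambda(\theta)]+W'(U(\theta))=O(\varsigma)$. By Lemma~\ref{lem:null}, the bracket in the definition of $\rho_1$ equals
\[
 e+\tfrac12W''(U(\theta))w^2+O(|w|^3+|w|\varsigma+\varsigma^2).
\]
Since $w=\phi-\psi\cdot\partial U_*+o(1)t$ and $e\ge\bar e$, we get, in coordinates rotated by $\varphi_0$,
\[
 \rho_1\ge\frac12\int\chi_L^2V(\phi-\psi\cdot\partial U_*)^2-\bigl(C/L+o(1)\bigr)t^2 .
\]
The right side is at least $-Ct^2$, and $\delta(v)\le t$. So~\eqref{eq:goal} holds if $|h|_{3L}\ge\frac12L^{-2}t$. If not, then $P\phi=h+\gamma^2(\Lambda(\theta)-\Lambda(\theta-\psi))$ satisfies $|P\phi|_{3L}\le L^{-2}t$. We apply Lemma~\ref{lem:coercive} to $\phi/t$ and $\psi/t$, with $\kappa=1/(4nC_1)$ and $c=2c_1$. Since $\delta(v)\le\min_{\mathcal T}|\phi-f|_L+o(1)t$, we obtain $\rho_1\ge c_1(\delta(v)^2-2\kappa t^2)$ for large $L$. With~\eqref{eq:chain} this is~\eqref{eq:goal}.\qed

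\section{Results}\label{sec:results}

Theorem~\ref{th:limit} controls defects of positive density. The next lemma, a relative of Rellich's theorem on the Helmholtz equation, shows that in the limit there are no others. It is proved in Appendix~\ref{app:rellich}. We define $\delta_*$ like $\delta$, with $\cC_*$ in place of $\cC$.

\begin{lemma}\label{lem:rellich}
Let $\nu$ be a $\sigma$-finite translation invariant measure on $C(\R^2)\setminus\cC_*$ that is concentrated on solutions of $Pv=0$, and let $\delta_*\in L^2(\nu)\cap L^4(\nu)$. Then $\nu$ is a countable sum of finite invariant measures.
\end{lemma}

\begin{theorem}\label{th:main}
For $(\gamma,m)$ near $(0,m_*)$, every state with $\mathcal E(\PP)\le\bar e$ is concentrated on $\cC$.
\end{theorem}
\begin{proof}
Let $\sigma\bydef\PP(d>\eta)$. By Proposition~\ref{prop:local}(a)--(c), for small $\gamma$,
\begin{equation}\label{eq:apriori}
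 \E\bigl[\gamma^{-2}h^2+\delta^2+\delta^4\bigr]\le C\sigma,\qquad\E\rho\le0 .
\end{equation}
If $\sigma=0$, then almost surely $v$ coincides with an element of $\cC$ on every disc of radius $L$. These elements are analytic, so $v\in\cC$. Suppose therefore that there are $(\gamma_n,m_n)\to(0,m_*)$ and such states $\PP_n$ with $\sigma_n>0$. Put $\nu_n\bydef\PP_n/\sigma_n$.

\emph{The limit measure.} Fix $R$. The distance between two elements of $\cC$ on $B_{R+1}$ is at most $C_R$ times their distance on a unit disc in $B_{R+1}$. By chaining discs and by interior elliptic estimates,
\[
 \dist_{H^4(B_R)}(v,\cC_*)\le C_R\Bigl(\sum_x\delta(\tau_xv)+|h|_{R+1}\Bigr)+o(1),
\]
where $x$ runs over a finite set and $o(1)\to0$ uniformly in $v$ as $n\to\infty$. By~\eqref{eq:apriori}, for each $t>0$ and large $n$, this distance exceeds $t$ on a set of $\nu_n$-measure at most $C_Rt^{-2}$. So the $\nu_n$ are bounded and tight outside every neighbourhood of the compact set $\cC_*$. By Prokhorov's theorem and a diagonal argument, a subsequence converges to a $\sigma$-finite measure $\nu$ on $C(\R^2)\setminus\cC_*$, when tested against bounded continuous functions that vanish near $\cC_*$.

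The measure $\nu$ is translation invariant. It is nonzero since $\nu_n(d>\eta)=1$. By~\eqref{eq:apriori} and lower semicontinuity, $\delta_*\in L^2(\nu)\cap L^4(\nu)$. For $b\in C_c^\infty$ and $t>0$, the open set $\{|\int vPb|>t\}$ has $\nu_n$-measure $O(\gamma_n^2)$. Hence $Pv=0$ almost everywhere. Such $v$ are analytic, so $d>0$ almost everywhere.

\emph{Its energy.} For $0<t<\eta/2$ let $b_t\bydef\min(1,(d/t-1)_+)$. By Proposition~\ref{prop:local}(c) and~\eqref{eq:apriori}, $\int(1-b_t)\rho\,d\nu_n\ge-C\gamma_n^2$. Since $\rho\ge-C$, we deduce
\[
 \int b_t\rho_*\,d\nu\le\liminf_{n\to\infty}\int b_t\rho\,d\nu_n\le0 .
\]
By (c) and (d), $\rho_*\ge0$ if $d\le\eta$ and $Pv=0$. So the negative part of $\rho_*$ is integrable, and letting $t\to0$ gives $\int\rho_*\,d\nu\le0$.

On the other hand, by Lemma~\ref{lem:rellich}, $\nu$ is a sum of positive multiples of states. These satisfy the hypotheses of Theorem~\ref{th:limit} and give no mass to $\cC_*$. For each of them $\E\rho_*=\E W(v)>0$. This is a contradiction.
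\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:intro}]
Choose $m_0<m_*<m_1$ and $\gamma_0$ so that Theorem~\ref{th:main} applies for $m\in[m_0,m_1]$. Part (b) is Proposition~\ref{prop:KAM}, with $\tilde u(x)=\gamma U(\lambda x,0)$. Every state on $\cQ$ has energy $e$. So the least energy is $\bar e$, and the ground states are the states on $\cQ$ if $e<0$, and the states on $\cC$ if $e=0$.

As an infimum of nondecreasing affine functions of $m$, $\bar e$ is concave and nondecreasing. As $\gamma\to0$, $e$ tends to the mean of $W(U_m)$, which has the sign of $m-m_*$. Hence there is $m_c\in(m_0,m_1)$, tending to $m_*$, with $\bar e<0$ for $m<m_c$ and $\bar e=0$ at $m_c$. For any $m>m_c$, every state has energy at least $\frac12(m-m_c)\E v^2$, which proves (a). Finally, as $m\uparrow m_c$, a subsequence of the pairs $(U,\lambda)$ converges smoothly. The limit defines a nonzero state of energy zero at $m_c$. By Theorem~\ref{th:main} it lies on $\cQ$, so $e=0$ at $m_c$. This proves (c).
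\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
No element of $\cQ$ is periodic, since its frequencies generate a dense group. This gives (a). Cutting off $\tilde u$ near the boundary of a large square shows that the mean energy of $u_n$ tends to that of $\tilde u$. The states defined by the $u_n$ are tight, and by lower semicontinuity their limits are ground states. This gives (b). If a compactly supported perturbation lowered the energy of $\tilde u$, then by almost periodicity so would its translates along a relatively dense set, by a uniform amount. Applying well separated ones in a large square, and cutting off, yields a periodic function that contradicts (a).
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We determined the ground states of the Lifshitz-Petrich model for small $\gamma$ and all $\mu\ge m_0\gamma^2$. Across the curve $\mu=m_c(\gamma)\gamma^2$ they jump from zero to a twelvefold quasicrystal, whose 24 main waves have amplitude close to $16\gamma/423$. No values of $\gamma$ have to be excluded on account of the small divisors, because the symmetry keeps the ratios of the frequencies fixed.

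The main limitation is that $m_0$ and $\gamma_0$ come from compactness and are not explicit. We do not determine how far the phase extends. It does not reach the hexagonal phase directly. In the limit problem at $m=-0.03$, the quasicrystal and the hexagons have energies close to $-0.00416$ and $-0.00414$, while twelve waves on a subsystem $A_3\subset D_4$ give $-0.00435$.

We mention two open problems. The first is the tenfold case $q=2\cos(\pi/5)$. The resonant triangles again close up in finite stars, but these have 60 vectors, and the analogue of Lemma~\ref{lem:star} may call for a computer-assisted proof. The second is the three-dimensional problem. There a triangle can rotate about an edge, so there are no finite stars, and our argument does not decide whether the body-centred cubic pattern is a ground state of the Swift-Hohenberg energy.

\appendix

\section{The resonances}\label{app:res}

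We prove Lemma~\ref{lem:res}. The number $|k|^2|k^*|^2$ is the field norm of $k$, hence a positive integer. If $k\in\cM$ and $|k|=1$, then all conjugates of $k$ have modulus one, so $k$ is a power of $\zeta$ by Kronecker's theorem. Since $1+\zeta$ is a unit, (a) follows.

We have $N=1$ on $\cR$. The associated bilinear form is invariant under multiplication by $\zeta$, and it takes the values $-\frac12,\frac12,0$ on $(1,\zeta),(1,\zeta^2),(1,\zeta^3)$. So $(\cM,2N)$ is an even lattice of rank four with at least 24 roots, which proves (b).

The set $\cS$ consists of twelve orbits of the dihedral group, distinguished by $|Q|$. For each of them, the table gives the number of ordered representations $Q=k+k'$ with $k,k'\in\Sigma$ and with $k,k'\in\cR$. For the remaining vectors $k$ it lists the \emph{offset}, that is, the angle between $k$ and the nearest vector of $\cR$ of the same length. The offsets follow from the law of cosines and are given in degrees, to within $0.01$. If $Q$ lies on a mirror axis, the remaining $k$ come in mirror pairs, and each pair is listed once. Only the two orbits marked $\dagger$ are off the axes.
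\[
\begin{array}{c|c|c|c|l|l}
|Q|^2&N(Q)&\text{in }\Sigma&\text{in }\cR&\text{offsets, }|k|=q&\text{offsets, }|k|=1\\\hline
1,\quad 2+\sqrt3&1&8&8&&\\
2&2&8&6&8.53&\\
4+2\sqrt3&2&6&6&&\\
2-\sqrt3&3&4&2&7.70&\\
3&3&8&2&11.63,\ 13.93&4.44\\
4+\sqrt3\ \dagger&3&6&2&2.09,\ 12.41,\ 14.50&12.41\\
5+2\sqrt3\ \dagger&3&6&2&6.05,\ 10.21,\ 13.75&10.21\\
6+3\sqrt3,\quad 7+4\sqrt3&3&2&2&&\\
4&4&7&1&13.83,\ 14.40&11.52\\
8+4\sqrt3&4&1&1&&
\end{array}
\]
The first row proves (c). In each of the last two columns the entries are distinct, and none is $0$ or $15$. So if $(k,Q)$ and $(k,Q')$ both occur with $k\notin\cR$, the two pairs are related by an element of the dihedral group. This element fixes $k$, which is not on a mirror axis, so it is the identity. This proves (d).\qed

\section{The terms of first order}\label{app:null}

We prove Lemma~\ref{lem:null}. Call its left side $\mathcal A$, and write $\equiv$ for equality up to divergences and terms of at least second order in $s$, $\nabla\varphi$ and their derivatives. With $\mathsf D_j\bydef(K_\varphi e_j)\cdot\partial$, the chain rule reads
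\[
 \partial_{x_j}[f(\theta,\varphi)]=\mathsf D_jf+\partial f\cdot s_j+\partial_\varphi f\,\partial_{x_j}\varphi .
\]
By Lemma~\ref{lem:res}(a), $\mathsf D\cdot\mathsf D=\lambda^2\Delta_y$ is invertible on smooth functions on $\T$ of mean zero. So every such function is of the form $\mathsf D\cdot f$, and every field $f$ with $\mathsf D\cdot f=0$ is its mean plus $\mathsf D^\perp Y$ for some $Y$.

The term of order zero in $\mathcal A$ is a function on $\T$ with mean $e$. We write its oscillating part as $\mathsf D\cdot f$, and integrate by parts in the linear terms. This gives
\[
 \mathcal A\equiv e+\sum_jb_j(\theta,\varphi)\cdot s_j+\mathsf z(\theta,\varphi)\cdot\nabla\varphi .
\]
Since $P_\lambda\Lambda+W'(U)=0$ and $P_\lambda U=\gamma^2\Lambda$, every map $(\theta_0+K_\varphi x,\varphi)$ with constant $\varphi$ is critical for $\int\mathcal A$ under compactly supported variations. Varying $\theta$ gives $\mathsf D\cdot b=0$, so $b=\bar b(\varphi)+\mathsf D^\perp Y$. After an integration by parts, $\mathsf D^\perp Y$ contributes a multiple of $\operatorname{curl}s=-\operatorname{curl}K_\varphi$. This is linear in $\nabla\varphi$, and we absorb it in $\mathsf z$.

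To find $\bar b$, take $\varphi$ and $s$ constant and average over $\theta_0\in\T$. Divergences drop out, so $\bar b$ is the derivative of $K\mapsto\sum_kp(K^T(k,k^*))\hat U_k\hat\Lambda_k$ at $K_\varphi$. Up to a rotation it equals $\sum_kw_k\,(k,k^*)\otimes k$, where $w_{\zeta k}=w_k$ and $\sum w_k|k|^2$ is the left side of~\eqref{eq:stress}. Averaging over $k\mapsto\zeta^jk$ turns $k^*\otimes k$ into zero and $k\otimes k$ into $\frac12|k|^2$ times the identity. Hence $\bar b=0$, and $\mathcal A\equiv e+\mathsf z\cdot\nabla\varphi$.

Varying $\varphi$ now gives $\mathsf D\cdot\mathsf z=0$, so $\mathsf z=\bar{\mathsf z}(\varphi)+\mathsf D^\perp Y'$, and $\mathsf D^\perp Y'\cdot\nabla\varphi\equiv0$. Replacing $(\theta,\varphi)(x)$ by $(\theta(-x),\varphi(-x)+\pi)$ and averaging the two identities, we may assume that $\bar{\mathsf z}(\varphi+\pi)=-\bar{\mathsf z}(\varphi)$. Then $\bar{\mathsf z}$ has a periodic primitive, so $\bar{\mathsf z}\cdot\nabla\varphi$ is a divergence. Finally we average $X$ over $\mathbb Z_{12}$. Every step is continuous in $(U,\Lambda,\lambda,\gamma,m)$ for the $C^\infty$ topology, and these data converge by Proposition~\ref{prop:KAM}.\qed

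\section{Infinite invariant measures}\label{app:rellich}

We prove Lemma~\ref{lem:rellich}. After removing a maximal disjoint family of invariant sets of finite positive measure, we may assume that there are no such sets, and we must show that $\nu=0$. Now every invariant function in $L^1(\nu)$ or $L^2(\nu)$ vanishes. So spectral measures have no atom at $\xi=0$, and the multiplier $\mathcal B\bydef\xi/\bar\xi$ is defined on $L^2(\nu)$. Let $\partial_\pm\bydef-i(\partial_{x_1}\pm i\partial_{x_2})$, with symbols $\xi$ and $\bar\xi$. On solutions of $\Delta f=-f$ these operators are inverse to each other. For such $f$ we put $f_j\bydef\partial_+^jf$, $j\in\mathbb Z$. The product rule gives
\begin{equation}\label{eq:transport}
 \partial_-(f_{i+1}f_{j+1})=\partial_+(f_if_j).
\end{equation}

\emph{A linear statement.} Let $f$ be a field with $\Delta f=-f$ that lies in $L^2(\nu)\cap L^4(\nu)$ together with all its derivatives. We claim that $f=0$. We may assume that $f$ is real. By~\eqref{eq:transport}, $f_{i+1}f_{j+1}=\mathcal B(f_if_j)$. Since $\mathcal B$ is even, $\int f_if_jf_kf_l\,d\nu$ is unchanged if two indices are raised by one and the other two are lowered by one. For $E\bydef f^2+|\nabla f|^2=f_0^2-f_1f_{-1}$ we have
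\[
 -|\nabla E|^2=(\partial_+E)(\partial_-E)=(f_0f_1-f_2f_{-1})(f_0f_{-1}-f_1f_{-2}).
\]
The index lists $(1,1,0,-2)$, $(-1,-1,2,0)$ and $(1,-1,2,-2)$ all arise from $(0,0,1,-1)$ by such a move. So the four products have the same integral, and $\int|\nabla E|^2d\nu=0$. Thus $E$ is invariant and integrable, and $f=0$. By scaling, the same holds if $\Delta f=-q^2f$.

\emph{The orientation.} Let $v^\circ\in\cC_*$ attain $\delta_*(v)$. By elliptic estimates, every derivative of $v-v^\circ$ at the origin is $O(\delta_*)$. Hence every quadratic differential polynomial in $v$ that vanishes on $\cC_*$ lies in $L^2(\nu)$. Let $f\bydef(\Delta+q^2)v$, so that $\Delta f=-f$. Let $\mathcal F\bydef\prod_{Q\in\cS}(1+|Q|^{-2}\Delta)$ and
\[
 \Phi\bydef-\mathcal F(f_1f_{11}),\qquad\Psi\bydef-\mathcal F(f_0f_{10}).
\]
On $\cQ_*$, the operator $\mathcal F$ extracts the mean of these products. There $\Psi=0$ and $\Phi=c_0\,\Omega$, where $c_0>0$ is a constant and $\Omega$ is the common twelfth power of the wave vectors of length one. So $\Psi$, $\nabla\Phi$ and their derivatives lie in $L^2(\nu)$. By~\eqref{eq:transport}, $\Phi_\infty\bydef\Phi-\mathcal B\Psi$ satisfies $\partial_-\Phi_\infty=0$. Its gradient lies in $L^2(\nu)$ and has spectrum in $\{0\}$, so $\Phi_\infty$ is invariant. Let $\Omega_\infty\bydef\Phi_\infty/|\Phi_\infty|$, or $1$ if $\Phi_\infty=0$. If $v^\circ\ne0$, then
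\[
 |\Omega_\infty-\Omega(v^\circ)|\le C\min(1,\ \delta_*+|\mathcal B\Psi|),
\]
and the right side lies in $L^2(\nu)\cap L^4(\nu)$.

\emph{Conclusion.} Consider the two fields
\[
 (\partial_+^{12}-\Omega_\infty)(\Delta+q^2)v,\qquad(\partial_+^{12}+q^{12}\Omega_\infty)(\Delta+1)v .
\]
Both expressions vanish at $v=0$ and, since $(1+\zeta)^{12}=-q^{12}$, on the elements of $\cQ_*$ with $\Omega=\Omega_\infty$. By the bounds above, the two fields and their derivatives lie in $L^2(\nu)\cap L^4(\nu)$. They solve Helmholtz equations, so they vanish by the linear statement. Hence almost every $v$ is a sum of at most 24 plane waves, and $x\mapsto\delta_*(\tau_xv)^2$ is almost periodic. Its mean value is an invariant function of $v$, and it is integrable by Fatou's lemma, so it is zero. Thus $\delta_*(v)=0$, and $v\in\cC_*$ by analyticity. Since $\nu$ gives no mass to $\cC_*$, we conclude that $\nu=0$.\qed

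\end{document}
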